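\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Leaves of general foliations]
{Hyperbolicity and Algebraic Leaves\\ of Zariski-General Foliations on Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
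Let $n,d\geqslant2$. We show that a Zariski-general foliation by curves
of degree $d$ on $\PP^n$ admits no nonconstant tangent entire curve, even
one passing through the singular points. Given a bound on the geometric
genus, a Zariski-general foliation has no invariant algebraic curve within
that bound. Given a bound on the multiplicities, it has no proper
positive-dimensional invariant subvariety within that bound, and in
particular no smooth one. No restriction is placed on the degrees of
these subvarieties. The proofs use a residue formula for singular
invariant subvarieties, the monodromy of the singular points and their
eigenvalues, and a linear system adapted to the tangent branches.
Subvarieties of unbounded genus and multiplicity are not excluded, but we
show that they force resonances at many singular points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

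Fix $n\geqslant2$ and $d\geqslant2$, and put
\[
 L=\OO_{\PP^n}(d-1),\qquad W=H^0(\PP^n,T_{\PP^n}\otimes L).
\]
A foliation by curves of degree $d$ is given by a section $v\in W$. A
property holds for \emph{general} $v$ if it holds on a nonempty
Zariski-open subset of $W$, and for \emph{very general} $v$ if it holds on
a countable intersection of such subsets. Subvarieties are reduced and
irreducible, and we call one \emph{nontrivial} if its dimension lies
between $1$ and $n-1$. A closed subscheme is \emph{invariant} if the local
vector fields representing $v$ preserve its ideal. A holomorphic curve $f$
is \emph{tangent} to $v$ if $f'\wedge v(f)\equiv0$. It may meet the zero
set $Z(v)$.

Jouanolou~\cite{Jo} proved that a very general foliation of the plane has
no invariant curve. Lins Neto~\cite{LN88} obtained this on a dense
Euclidean open set, and Lins Neto and Soares~\cite{LNS} did the same for
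curves in $\PP^n$. Coutinho and Pereira~\cite{CP} excluded invariant
subvarieties of every dimension for very general foliations of large degree
on any projective manifold. On $\PP^n$, this follows for all $d\geqslant2$
from the foliations with dense leaves constructed by Loray and
Rebelo~\cite{LR}. On the transcendental side, the leaves in
$\PP^n\setminus Z(v)$ are hyperbolic when the zeros of $v$ are
nondegenerate~\cite{LN00}. Entire curves through $Z(v)$ are excluded by a
theorem of Brunella~\cite{Br} when the singularities are hyperbolic and
there is no invariant curve.

These nonexistence theorems for algebraic leaves and for entire curves
through $Z(v)$ do not produce Zariski-open sets. Invariant subvarieties of
each degree impose their own closed condition. Moreover, the foliations
with a positive rational ratio of eigenvalues are Zariski dense, and such a
singular point can lie on infinitely many invariant branches. A Zariski-open
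statement has to cover most of these foliations.

One way to obtain it is a uniform bound for the degree of invariant
subvarieties, which is the Poincar\'e problem. No bound exists in terms of
$d$ alone~\cite{LN02}. Bounds are known under additional hypotheses, for
instance for nondicritical plane curves~\cite{Ca}, for smooth
hypersurfaces~\cite{So}, for certain curves in $\PP^n$~\cite{EK}, and, in
terms of the genus, for integrable plane foliations of general
type~\cite{Pe}. Xie and Zhao~\cite{XZ} recently used a bound of this kind
on surfaces of general type to pass from very general to general surfaces
in $\PP^3$.

Here we carry out that passage for the foliations themselves, in every
dimension and every degree $d\geqslant2$. We settle it for entire curves,
for curves of bounded genus, and for subvarieties of bounded multiplicity.

\subsection{Main results}

\begin{thm}\label{thm:main}
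Fix integers $g_0\geqslant0$ and $b\geqslant1$. A general $v\in W$ has the
following properties.
\begin{enumerate}
\item Every entire curve $f\colon\CC\to\PP^n$ tangent to $v$ is constant.
\item No invariant curve has geometric genus at most $g_0$.
\item No nontrivial invariant subvariety has multiplicity at most $b$ at
all its points. In particular, none is smooth.
\end{enumerate}
\end{thm}

The range $d\geqslant2$ is optimal, since all three assertions fail for
linear vector fields. Theorem~\ref{thm:main} follows from two more precise
statements. Put
\[
 N=1+d+\dots+d^n,\qquad h=\binom{n+d-1}{n}.
\]
At a zero $p$, the section $v$ has a linear part
$Dv_p\in\operatorname{End}(T_p\PP^n)\otimes L_p$, with eigenvalues
$\lambda_{p,1},\dots,\lambda_{p,n}\in L_p$. The zero is
\emph{nondegenerate} if none of them vanishes. If all zeros are
nondegenerate, there are $N$ of them.

\begin{thm}\label{thm:mult}
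Fix $b\geqslant1$. For general $v\in W$, every nontrivial invariant
subvariety has multiplicity greater than $b$ at no fewer than $h-1$ zeros
of $v$.
\end{thm}

The second statement has an explicit hypothesis and explicit bounds.

\begin{thm}\label{thm:genus}
Let $q\geqslant2$ be an integer, and put $D=2nNq$ and $\kappa=qD$. Assume
that all zeros of $v$ are nondegenerate and that
\begin{equation}\label{eq:ratio}
 a\lambda_{p,i}\ne a'\lambda_{p,j}
 \qquad\text{for } p\in Z(v),\ i\ne j,\ a,a'\in\{1,\dots,\kappa\}.
\end{equation}
Then there is a curve $\Gamma\subset\PP^n$, possibly empty or reducible,
of degree at most $D^{n-1}$, with the following properties.
\begin{enumerate}
\item Every invariant curve $C\not\subset\Gamma$, of geometric genus $g$,
satisfies
\[
 \Bigl(d-1-\frac1q\Bigr)\deg C\leqslant2g-2\leqslant(d-1)\deg C .
\]
\item Every nonconstant entire curve tangent to $v$ lies in $\Gamma$.
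\end{enumerate}
\end{thm}

The open set in Theorem~\ref{thm:main} depends on $g_0$ and $b$. We do not
prove that a general foliation has no nontrivial invariant subvariety at
all. For arbitrary subvarieties we obtain the following restrictions.

\begin{cor}\label{cor:rare}
Let $\mathcal E\subset W$ be the set of sections having a nontrivial
invariant subvariety.
\begin{enumerate}
\item If $d\geqslant5$, then outside a proper Zariski-closed subset,
$\mathcal E$ is contained in a countable union of subvarieties of
codimension at least $\bigl\lfloor\frac1{n+1}\binom{n+d}{n}\bigr\rfloor$.
\item For every $d\geqslant2$ and every number field $K\subset\CC$, the set
$\mathcal E\cap W(K)$ is thin in the sense of Serre.
\end{enumerate}
\end{cor}

\subsection{Outline of the proofs}

An invariant subvariety of dimension $k$ has a residue at each zero of $v$.
These residues determine its degree, and they give a linear relation among
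the evaluations of sections of $L^k$ at the zeros. We derive both facts
by Bott's localization method~\cite{Bo}. Residues on singular invariant
varieties were studied by Lehmann and Suwa~\cite{LS}, and our local terms
are the equivariant multiplicities of Joseph and Rossmann; see~\cite{Ro}.

When the multiplicities are bounded, there are only finitely many possible
relations. Those which do not hold identically in $v$ are avoided on a
Zariski-open set. A relation which does hold identically can be transported
by monodromy. Following the method of Harris~\cite{Ha}, we show that
monodromy permutes the zeros, and the eigenvalues at each zero,
arbitrarily. This forces the relation to be symmetric, and the Baum--Bott
theorem then bounds the degree. Galois actions on the singular points have
been used to exclude algebraic leaves in~\cite{CP,CS}.

For Theorem~\ref{thm:genus}, the tautological inequality shows that a curve
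of small genus passes through $Z(v)$ very often. Under~\eqref{eq:ratio},
each passage follows one of $n$ fixed arcs to order $\kappa$. A form of
degree $D$ vanishing on these arcs must then vanish on the curve. This is a
uniform counterpart of McQuillan's refined tautological
inequality~\cite{McQ} (see~\cite{De} for higher dimension), and it is close
in spirit to Eremenko's finiteness property~\cite{Er}.

\subsection{Structure of the paper}

Section~\ref{sec:res} establishes the residue formulas, and
Section~\ref{sec:mono} analyses them under monodromy.
Section~\ref{sec:curves}, which is independent of these two sections,
proves Theorem~\ref{thm:genus}. The remaining statements are deduced in
Section~\ref{sec:proofs}.

\section{Residues of invariant subvarieties}\label{sec:res}

Let $W^\circ\subset W$ be the Zariski-open set of sections all of whose
zeros are nondegenerate with pairwise distinct eigenvalues. For
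$I\subset\{1,\dots,n\}$, write $\lambda_{p,I}=\prod_{i\in I}\lambda_{p,i}$.

\begin{prop}\label{prop:res}
Let $v\in W^\circ$, and let $Y$ be an invariant subvariety of dimension
$k\geqslant1$. There are integers $m_{p,I}\geqslant0$, indexed by
$p\in Z(v)$ and $|I|=k$, with $\sum_Im_{p,I}=\mult_pY$, such that the
elements
\begin{equation}\label{eq:ep}
 e_p=\sum_{|I|=k}\frac{m_{p,I}}{\lambda_{p,I}}\in L_p^{-k}
\end{equation}
satisfy
\begin{align}
 \sum_{p\in Z(v)}e_p\,s(p)&=0
   \qquad\text{for all } s\in H^0(\PP^n,L^k),\label{eq:relation}\\
 \sum_{p\in Z(v)}e_p\,(\tr Dv_p)^k&=(n+d)^k\deg Y.\label{eq:degree}
\end{align}
\end{prop}

We use three standard facts on analytic cycles, for which see~\cite{Ch}.
Integration over an analytic set is a closed current. This current varies
continuously on a Chow variety. The dilates of an analytic germ converge as
currents to its tangent cone cycle, whose degree is the multiplicity of the
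germ.

\subsection{Cones tangent to a linear field}

Let $A=\sum\lambda_iz_i\partial_i$ on $\CC^n$, with all $\lambda_i\ne0$.
Let $C$ be an effective $k$-cycle whose components are cones tangent to
$A$. Choose a smooth function $\chi$ which vanishes near $0$ and equals $1$
outside a compact set. Choose also a smooth $(1,0)$-form $\psi$ on
$\CC^n\setminus\{0\}$ with $\psi(A)=1$. Set
\[
 R(C)=\int_C\dd\chi\wedge\psi\wedge(\dbar\psi)^{k-1}.
\]

\begin{lem}\label{lem:cone}
There are integers $m_I\geqslant0$ with $\sum_{|I|=k}m_I=\deg C$ such that
\[
 R(C)=(2\pi\sqrt{-1})^k\sum_{|I|=k}\frac{m_I}{\lambda_I}.
\]
\end{lem}

\begin{proof}
We have $\iota_A\dbar\psi=-\dbar(\psi(A))=0$. On the regular part of
$C\setminus\{0\}$, the form $(\dbar\psi)^k$ has top degree and is killed by
a nowhere vanishing tangent field, so it is zero. Thus
$\psi\wedge(\dbar\psi)^{k-1}$ is closed there. By Stokes' theorem, $R(C)$
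does not depend on $\chi$.

It does not depend on $\psi$ either. Given two choices, a partition of
unity produces a third which agrees with the first on a ball and with the
second outside a larger ball. We may then place the support of $\dd\chi$ in
either region.

An invertible diagonal matrix $\sigma$ commutes with $A$, so it pulls back
$(\chi,\psi)$ to another admissible pair. Hence $R(\sigma C)=R(C)$. Now $R$
is continuous on the Chow variety of $(k-1)$-cycles in $\PP^{n-1}$. By
Borel's fixed point theorem, the closure of the torus orbit of $C$ contains
a fixed cycle. Such a cycle has the form $\sum m_I[\CC^I]$, where $\CC^I$
is a coordinate subspace and $\sum m_I=\deg C$.

On $\CC^I$, put $u_i=\lambda_iz_i$ and take
$\psi=\sum\bar u_i\,\dd z_i/|u|^2$. Then
\[
 \psi\wedge(\dbar\psi)^{k-1}
 =\lambda_I^{-1}\,\partial\log|u|^2\wedge
   (\dbar\partial\log|u|^2)^{k-1}.
\]
The Bochner--Martinelli formula gives
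$R(\CC^I)=(2\pi\sqrt{-1})^k/\lambda_I$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
At each zero $p$, trivialize $L$ and choose coordinates $z$ in which the
linear part $A$ of $v=\sum v_i\partial_i$ is diagonal. The ideal of leading
forms of $Y$ at $p$ is stable under $A$. Therefore the components of the
tangent cone cycle $C_p$ are tangent to $A$. Let $m_{p,I}$ be the integers
attached to $C_p$ by Lemma~\ref{lem:cone}.

Let $\alpha_j$, for $0\leqslant j\leqslant k$, be smooth $(j,j)$-forms on
$\PP^n$ with values in $L^{k-j}$ such that
\begin{equation}\label{eq:closed}
 \dbar\alpha_j=\iota_v\alpha_{j+1}\qquad(0\leqslant j<k).
\end{equation}
We claim that
\begin{equation}\label{eq:loc}
 \int_Y\alpha_k=(2\pi\sqrt{-1})^k\sum_{p\in Z(v)}e_p\,\alpha_0(p).
\end{equation}

Choose a smooth $L^{-1}$-valued $(1,0)$-form $\psi$ on
$\PP^n\setminus Z(v)$ with $\psi(v)=1$, equal to
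$\sum\bar v_i\,\dd z_i/\sum|v_i|^2$ near each zero. Consider the scalar
form
\[
 \eta=\sum_{j=0}^{k-1}\alpha_j\wedge\psi\wedge(\dbar\psi)^{k-1-j}.
\]
By~\eqref{eq:closed} and $\iota_v\dbar\psi=0$,
\[
 \iota_v\eta
 =\sum_{j=1}^{k-1}\dbar\alpha_{j-1}\wedge\psi\wedge(\dbar\psi)^{k-1-j}
  +\sum_{j=0}^{k-1}\alpha_j\wedge(\dbar\psi)^{k-1-j}.
\]
After applying $\dbar$, the sums telescope to
$\dbar\iota_v\eta=\dbar\alpha_{k-1}=\iota_v\alpha_k$. Thus
$\iota_v(\alpha_k+\dbar\eta)=0$. As $v$ is tangent to $Y$, it follows that
$\alpha_k=-\dbar\eta=-\dd\eta$ on $Y_{\rm reg}\setminus Z(v)$.

For small $r>0$, let $\chi_r$ equal $\chi(z/r)$ near each zero and $1$
elsewhere. Stokes' theorem gives
\[
 \int_Y\chi_r\alpha_k=\int_Y\dd\chi_r\wedge\eta .
\]
Near $p$, substitute $z=rw$ and let $r\to0$. On the support of $\dd\chi$,
the form $\psi$ converges smoothly to the corresponding form for $A$. The
forms $\alpha_j$ with $j\geqslant1$ tend to zero, and $\alpha_0$ tends to
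$\alpha_0(p)$. The dilates of $Y$ tend to $C_p$. Hence the contribution of
$p$ tends to $\alpha_0(p)R(C_p)$, which proves~\eqref{eq:loc}.

Taking $\alpha_0=s$ and $\alpha_j=0$ for $j\geqslant1$
gives~\eqref{eq:relation}.

For~\eqref{eq:degree}, put $M=K_{\PP^n}\otimes L^{-1}=\OO(-n-d)$. Define
$\mathcal D\colon M\to M\otimes L$ by
$\mathcal D\omega=\dd(\iota_v\omega)$. It satisfies
$\mathcal D(g\omega)=v(g)\omega+g\mathcal D\omega$. Let $\nabla$ be a Chern
connection on $M$, with local connection form $\theta$ and curvature
$\Theta=\dbar\theta$. Then $\mu=\mathcal D-\nabla_v$ is a smooth section of
$L$, given locally by $\operatorname{div}v-\theta(v)$. Consequently
\[
 \dbar\mu=\iota_v\Theta,\qquad \mu(p)=\tr Dv_p\quad(p\in Z(v)).
\]
The forms $\alpha_j=\binom kj\mu^{k-j}\Theta^j$ therefore
satisfy~\eqref{eq:closed}. The class of $\Theta$ is $2\pi\sqrt{-1}(n+d)$
times the hyperplane class, so~\eqref{eq:loc} becomes~\eqref{eq:degree}.
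\end{proof}

\section{Monodromy reduction}\label{sec:mono}

\subsection{Prescribing one linear part}

In an affine chart, the elements of $W$ are the fields $P+QE$. Here $P$ is
a polynomial field of degree at most $d$, $Q$ is a homogeneous polynomial
of degree $d$, and $E=\sum z_i\partial_i$. Fix a point $p$ and an element
$A\in\operatorname{End}(T_p\PP^n)\otimes L_p$. Let $W_A$ be the nonempty
affine space of sections with $v(p)=0$ and $Dv_p=A$.

\begin{lem}\label{lem:others}
For general $v\in W_A$, all zeros other than $p$ are nondegenerate with
pairwise distinct eigenvalues. In particular, $W^\circ$ is nonempty.
\end{lem}

\begin{proof}
Given $p'\ne p$, choose affine coordinates with $p=0$ and
$p'=(1,0,\dots,0)$. The fields
\[
 z_1^2\partial_i,\qquad z_1z_j\partial_j\ \ (j\geqslant2),\qquad
 z_1^2(E-\partial_1)
\]
belong to $W$ and vanish to order two at $p$. The first family shows that
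$v(p')=0$ defines an affine subspace of codimension $n$ in $W_A$. The other
fields vanish at $p'$, and their linear parts there span the diagonal
matrices. Adding a general diagonal matrix to a given matrix makes it
invertible with distinct eigenvalues. Hence the sections with a bad zero at
$p'$ have codimension at least $n+1$ in $W_A$. The point $p'$ varies in
dimension $n$, and the lemma follows.
\end{proof}

\subsection{The monodromy group}

Let $\widetilde W$ parametrize a section $v\in W^\circ$ together with an
ordering $p_1,\dots,p_N$ of its zeros and an ordering of the eigenvalues at
each zero. The map $\widetilde W\to W^\circ$ is a finite \'etale torsor
under
\[
 G=(\mathfrak S_n)^N\rtimes\mathfrak S_N .
\]

\begin{prop}\label{prop:mono}
The monodromy group is $G$. Equivalently, $\widetilde W$ is irreducible.
\end{prop}

\begin{proof}
The triples $(v,p,p')$ with $p\ne p'$ and $v(p)=v(p')=0$ form a vector
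bundle over an irreducible base. Monodromy is therefore doubly transitive
on the zeros.

Take $A=\operatorname{diag}(0,1,\dots,n-1)$ at $p=0$, and let $v\in W_A$ be
general. The equations $v_2=\dots=v_n=0$ define a smooth germ tangent to
the first axis. On this germ, $v_1=cz_1^2+O(z_1^3)$ with $c\ne0$. By
Lemma~\ref{lem:others}, the section $v-t\partial_1$ lies in $W^\circ$ for
small $t\ne0$. A loop around $t=0$ exchanges its two zeros near $p$ and
fixes the others. A doubly transitive group containing a transposition is
the full symmetric group, so monodromy surjects onto $\mathfrak S_N$.

Now take $A=\mathrm{Id}$ and a general $v\in W_A$. For $B$ in a small ball
of matrices, consider $v+Bz$. Its zeros other than $p$, and their
eigenvalues, are single-valued functions of $B$. Its linear part at $p$ is
$\mathrm{Id}+B$. Let $B$ be a fixed small multiple of the companion matrix
of a polynomial with $n$ distinct roots in the unit disc. Moving these
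roots realizes every permutation of the eigenvalues at $p$. Thus the
monodromy group contains one factor $\mathfrak S_n$, and by transitivity it
contains all of them.
\end{proof}

\begin{lem}\label{lem:position}
There is a nonempty Zariski-open subset $W'\subset W^\circ$ such that, for
$v\in W'$ and $k\geqslant1$, any $h$ zeros of $v$ impose independent
conditions on $H^0(\PP^n,L^k)$.
\end{lem}

\begin{proof}
For $v\in W^\circ$, the Koszul complex resolves $\mathcal I_{Z(v)}\otimes L$
by the bundles $\Omega^j\otimes L^{1-j}$, $1\leqslant j\leqslant n$. Bott's
formula gives $H^{j-1}(\PP^n,\Omega^j\otimes L^{1-j})=0$ for these $j$.
Hence no nonzero section of $L$ vanishes on $Z(v)$. Since $h=h^0(L)$, some
$h$ zeros impose independent conditions on $H^0(L)$.

By Proposition~\ref{prop:mono}, the closed subset of $\widetilde W$ where
$p_1,\dots,p_h$ fail to do so has smaller dimension. Let $W'$ be the
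complement of its image. For $k>1$, multiply by a section of $L^{k-1}$
which vanishes at no point of $Z(v)$.
\end{proof}

\subsection{Relations which hold identically}

Let $\widetilde W'$ be the preimage of $W'$. Fix $k\in\{1,\dots,n-1\}$, a
subset $J\subset\{1,\dots,N\}$ with $|J|=h-2$, and a family of integers
$m=(m_{j,I})$ indexed by $j\notin J$ and $|I|=k$. On $\widetilde W'$, put
\[
 e_j=\sum_{|I|=k}\frac{m_{j,I}}{\lambda_{p_j,I}}\quad(j\notin J),\qquad
 \varepsilon_j=\sum_{|I|=k}\frac1{\lambda_{p_j,I}}
 \quad(1\leqslant j\leqslant N).
\]
Write $\ev_j$ for evaluation at $p_j$, so that $e_j\ev_j$ and
$\varepsilon_j\ev_j$ are linear forms on $H^0(L^k)$. Let $V_J$ be the space
of linear forms annihilating all sections which vanish at the points $p_j$,
$j\in J$. By Lemma~\ref{lem:position}, these spaces form a vector bundle.
The condition
\begin{equation}\label{eq:X}
 \sum_{j\notin J}e_j\ev_j\in V_J
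\end{equation}
therefore defines a closed subset $X(k,J,m)\subset\widetilde W'$.

\begin{prop}\label{prop:sym}
Suppose that $X(k,J,m)=\widetilde W'$. Then the average
$c=\binom nk^{-1}\sum_Im_{j,I}$ is independent of $j\notin J$, and on
$\widetilde W'$ one has
\[
 e_j=c\,\varepsilon_j\quad(j\notin J),\qquad
 c\sum_{j=1}^N\varepsilon_j\ev_j=0 .
\]
\end{prop}

\begin{proof}
Fix $j\notin J$, and let $\sigma\in G$ permute only the eigenvalues at
$p_j$. Subtracting from~\eqref{eq:X} its pullback by $\sigma$ gives
$(e_j-\sigma^*e_j)\ev_j\in V_J$. By Lemma~\ref{lem:position},
$e_j=\sigma^*e_j$. Averaging over $\sigma$ yields $e_j=c_j\varepsilon_j$,
where $c_j=\binom nk^{-1}\sum_Im_{j,I}$.

Next exchange two indices $j,j'\notin J$. The same subtraction gives
\[
 (c_j-c_{j'})(\varepsilon_j\ev_j-\varepsilon_{j'}\ev_{j'})\in V_J .
\]
The $h$ points indexed by $J\cup\{j,j'\}$ are independent. Also
$\varepsilon_j\not\equiv0$, as one sees by taking a linear part close to
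the identity. Hence $c_j=c_{j'}$.

It follows that $\ell=c\sum_{j=1}^N\varepsilon_j\ev_j$ lies in $V_J$. Since
$\ell$ is $G$-invariant, it lies in $V_{J'}$ for every $J'$ with
$|J'|=h-2$. Let $J'$ run through the subsets of this size of a fixed set of
$h-1$ indices. By independence, the corresponding spaces have zero
intersection. Thus $\ell=0$.
\end{proof}

\section{Curves through the singular points}\label{sec:curves}

In this section, $v$, $q$, $D$ and $\kappa$ are as in
Theorem~\ref{thm:genus}.

\subsection{Tangent branches}

\begin{lem}\label{lem:branch}
For each $p\in Z(v)$ there is an ideal $\mathcal J_p\subset\OO_{\PP^n,p}$
of colength at most $n\kappa$ with the following property. Let
$\gamma\colon(\CC,0)\to(\PP^n,p)$ be a nonconstant germ tangent to $v$.
Then $v\circ\gamma=u\gamma'$, where $u$ has a simple zero at $0$, and
\[
 \ord_0(F\circ\gamma)\geqslant\kappa\qquad\text{for all }F\in\mathcal J_p .
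\]
\end{lem}

\begin{proof}
Trivialize $L$ near $p$, and let $\mm$ be the maximal ideal. The derivation
$v$ acts on $\mm/\mm^\kappa$. Its eigenvalues $\lambda_1,\dots,\lambda_n$
on $\mm/\mm^2$ are distinct by~\eqref{eq:ratio}. Choose local coordinates
$y_1,\dots,y_n$ such that the class of $y_j$ in $\mm/\mm^\kappa$ lies in
the generalized eigenspace of $\lambda_j$. Put
\[
 \mathcal J_p=\mm^\kappa+(y_iy_j:\ i\ne j).
\]
Its colength is $1+n(\kappa-1)$.

Let $\nu$ be the vanishing order of $\gamma$. Since $p$ is nondegenerate,
$v\circ\gamma$ has order $\nu$, whereas $\gamma'$ has order $\nu-1$. Hence
$u(t)=\mu t+O(t^2)$ with $\mu\ne0$. Comparing leading coefficients shows
that $\nu\mu=\lambda_i$ for some $i$.

If $\nu\geqslant\kappa$, there is nothing more to prove. Otherwise,
consider the pullback
\[
 \gamma^*\colon\mm/\mm^\kappa\longrightarrow t\CC[t]/(t^\kappa).
\]
It intertwines $v$ with $u\,\partial_t$, whose eigenvalues are
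$\mu,2\mu,\dots,(\kappa-1)\mu$. If $\gamma^*y_j\ne0$, then
$\lambda_j=a\mu$ for some $1\leqslant a<\kappa$, so
$\nu\lambda_j=a\lambda_i$. By~\eqref{eq:ratio}, this forces $j=i$. Thus
$\gamma^*$ annihilates $\mathcal J_p$.
\end{proof}

\subsection{The auxiliary linear system}

Let $\mathcal V$ be the space of forms of degree $D$ whose germ at every
$p\in Z(v)$ lies in $\mathcal J_p$.

\begin{lem}\label{lem:base}
The base locus of $\mathcal V$ has dimension at most one. The union
$\Gamma$ of its one-dimensional components has degree at most $D^{n-1}$.
\end{lem}

\begin{proof}
The codimension of $\mathcal V$ among forms of degree $D$ is at most
\[
 nN\kappa=\frac{D^2}{2}<\binom{D+2}{2}.
\]
A subvariety $S$ of dimension at least two dominates $\PP^2$ under a linear
projection. The restrictions to $S$ of the forms of degree $D$ therefore
span a space of dimension at least $\binom{D+2}{2}$. Hence $\mathcal V$
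does not vanish on $S$. It follows that $n-1$ general members of
$\mathcal V$ meet in a curve containing $\Gamma$, and B\'ezout's theorem
gives the degree bound.
\end{proof}

\subsection{Algebraic and entire curves}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Let $f$ be a nonconstant tangent map from a connected Riemann surface
$\Sigma$, with image not contained in $\Gamma$. Choose $P\in\mathcal V$
with $P\circ f\not\equiv0$. Write
\[
 \dd f=\varphi\cdot(v\circ f),
\]
where $\varphi$ is a nonzero meromorphic section of
$K_\Sigma\otimes f^*L^{-1}$. By Lemma~\ref{lem:branch}, the poles of
$\varphi$ are exactly the points of $f^{-1}(Z(v))$. They are simple, and
$P\circ f$ vanishes to order at least $\kappa$ at each of them.

For~(1), let $f$ be the normalization of $C$, and put
$\beta=\#f^{-1}(Z(v))$. Outside $Z(v)$ the curve $C$ is a leaf, hence
smooth, so $\varphi$ has no zeros. Therefore
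\[
 2g-2=(d-1)\deg C-\beta,\qquad 0\leqslant\kappa\beta\leqslant D\deg C .
\]
Since $D/\kappa=1/q$, this proves~(1).

For~(2), suppose that $\Sigma=\CC$. Let $T_f(r)$ be the characteristic
function, and let $N_\infty(r)$ be the counting function of the poles of
$\varphi$. Jensen's formula for $\varphi$ and the first main theorem for
$P$ give
\begin{equation}\label{eq:jensen}
\begin{aligned}
 (d-1)T_f(r)&\leqslant N_\infty(r)
   +\int_0^{2\pi}\log^+\|\varphi(re^{\sqrt{-1}\theta})\|
      \frac{\dd\theta}{2\pi}+O(1),\\
 \kappa N_\infty(r)&\leqslant D\,T_f(r)+O(1).
\end{aligned}
\end{equation}

Near any point $x\in\PP^n$, take affine coordinates $z$ centred at $x$.
Then $\|v\|\geqslant c|z|$ on a neighbourhood of $x$, for some $c>0$; when
$v(x)=0$, this is nondegeneracy. Where $f$ lies in that neighbourhood,
\[
 \|\varphi\|=\frac{\|f'\|}{\|v\circ f\|}
 \leqslant c'\sum_i\left|\frac{(z_i\circ f)'}{z_i\circ f}\right| ,
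\]
the sum being taken over the nonconstant functions $z_i\circ f$. Finitely
many such neighbourhoods cover $\PP^n$. By the logarithmic derivative
lemma, the integral in~\eqref{eq:jensen} is $O(\log T_f(r)+\log r)$ outside
a set of finite measure.

As $d-1-1/q>0$, we obtain $T_f(r)=O(\log r)$ along a sequence of radii
tending to infinity. Thus $f$ is rational. The closure of its image is an
invariant rational curve not contained in $\Gamma$, which
contradicts~(1).
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We need two results from the literature.

\begin{thm}[Loray--Rebelo~\cite{LR}]\label{thm:LR}
For all $n,d\geqslant2$, there is $v_0\in W$ with finitely many zeros such
that every leaf in $\PP^n\setminus Z(v_0)$ is dense in $\PP^n$.
\end{thm}

\begin{thm}[Baum--Bott~\cite{BB}]\label{thm:BB}
Let $\phi$ be a conjugation-invariant homogeneous polynomial of degree $n$
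on $n\times n$ matrices. If all zeros of $v\in W$ are nondegenerate, then
\[
 \sum_{p\in Z(v)}\frac{\phi(Dv_p)}{\det Dv_p}
 =\int_{\PP^n}\phi\bigl(T_{\PP^n}-L^{-1}\bigr).
\]
In particular, the sum is independent of $v$.
\end{thm}

\subsection{Subvarieties of bounded degree}

\begin{lem}\label{lem:bounded}
For each $B$, a general $v\in W$ has no nontrivial invariant subvariety of
degree at most $B$.
\end{lem}

\begin{proof}
Nontrivial subvarieties of degree at most $B$ have finitely many Hilbert
polynomials. Let $\mathcal H$ be the union of the corresponding Hilbert
schemes. Represent $v$ by a homogeneous field of degree $d$ on $\CC^{n+1}$.
For a fixed large $l$, a subscheme with homogeneous ideal $I$ is invariant
exactly when $v(I_l)\subset I_{l+d-1}$. This is a closed condition on
$W\times\mathcal H$. Its image in $W$ is closed, since $\mathcal H$ is
projective.

This image does not contain the section $v_0$ of Theorem~\ref{thm:LR}.
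Indeed, the reduced components of an invariant subscheme are
invariant~\cite{Se}, and a nontrivial invariant subvariety for $v_0$ would
contain a dense leaf.
\end{proof}

\subsection{Bounded multiplicity, bounded genus and hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
There are finitely many triples $(k,J,m)$ with $m_{j,I}\geqslant0$ and
$\sum_Im_{j,I}\leqslant b$ for all $j\notin J$. Remove from $W'$ the images
of those sets $X(k,J,m)$ which differ from $\widetilde W'$. By
Proposition~\ref{prop:mono}, a nonempty Zariski-open set remains. Let $v$
belong to it, and order its zeros and eigenvalues.

Suppose that a nontrivial invariant subvariety $Y$ of dimension $k$ has
multiplicity greater than $b$ at no more than $h-2$ zeros. Choose a set $J$
of $h-2$ indices containing those zeros. Let $m_{j,I}$ and $e_j$,
$1\leqslant j\leqslant N$, be given by Proposition~\ref{prop:res}, and let
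$m$ consist of the integers with $j\notin J$. By~\eqref{eq:relation}, the
set $X(k,J,m)$ contains a point over $v$. It is therefore all of
$\widetilde W'$, and Proposition~\ref{prop:sym} applies with some
$c\in[0,b]$.

Subtracting its relation from~\eqref{eq:relation} leaves
\[
 \sum_{j\in J}(e_j-c\,\varepsilon_j)\ev_j=0 .
\]
By Lemma~\ref{lem:position}, $e_j=c\,\varepsilon_j$ for $j\in J$ as well.
Let $\sigma_{n-k}$ be the elementary symmetric function of degree $n-k$ in
the eigenvalues. Then~\eqref{eq:degree} reads
\[
 (n+d)^k\deg Y
 =c\sum_{p\in Z(v)}\frac{\sigma_{n-k}(Dv_p)\,(\tr Dv_p)^k}{\det Dv_p}.
\]
By Theorem~\ref{thm:BB}, the degree of $Y$ is bounded in terms of $n$, $d$
and $b$. Lemma~\ref{lem:bounded} excludes such $Y$ on a smaller nonempty
Zariski-open set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $h\geqslant3$, assertion~(3) follows from Theorem~\ref{thm:mult}.

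The $1$-jet of a section at a given point is arbitrary. Hence the pairs
$(v,p)$ for which $p$ is a degenerate zero, or a zero
violating~\eqref{eq:ratio}, have codimension at least $n+1$ in
$W\times\PP^n$. A general $v$ therefore satisfies the hypotheses of
Theorem~\ref{thm:genus} with $q=2$.

For such $v$, an invariant curve of genus at most $g_0$ has degree at most
$\max\{D^{n-1},4g_0\}$. A nonconstant tangent entire curve is Zariski dense
in a component of $\Gamma$, which is then invariant of degree at most
$D^{n-1}$. Lemma~\ref{lem:bounded} gives~(1) and~(2).
\end{proof}

\subsection{Arbitrary invariant subvarieties}

Call a zero \emph{resonant} if its eigenvalues are linearly dependent over
$\QQ$.

\begin{lem}\label{lem:resonant}
If $v$ is general and has a nontrivial invariant subvariety, then at least
$h-1$ of its zeros are resonant.
\end{lem}

\begin{proof}
At a nonresonant zero, $v$ is formally linear and diagonal, and distinct
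monomials have distinct eigenvalues. Every invariant ideal in the completed
local ring is therefore monomial. The completed ideal of an invariant
subvariety is also radical, so it defines a reduced union of coordinate
subspaces. Its multiplicity is at most $2^n$. Apply Theorem~\ref{thm:mult}
with $b=2^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rare}]
For~(1), put $\rho=\bigl\lfloor\frac1{n+1}\binom{n+d}{n}\bigr\rfloor$.
Since $\binom{n+d}{n}=h(n+d)/d$, we have $\rho\leqslant h-1$. For
$d\geqslant5$, the Alexander--Hirschowitz theorem~\cite{AH} says that
$\rho$ general double points impose independent conditions on forms of
degree $d$. As $T_{\PP^n}\otimes L$ is a quotient of $\OO(d)^{n+1}$, the
$1$-jets of $v$ at these points can be prescribed arbitrarily.

Choose a section with nondegenerate zeros and distinct eigenvalues at these
points. Near it, the eigenvalues of these $\rho$ zeros define a submersion
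to $(\PP^{n-1})^\rho$. Since $W^\circ$ is dense, the map
\[
 \Phi\colon\widetilde W\longrightarrow(\PP^{n-1})^\rho,\qquad
 \Phi=\bigl([\lambda_{p_j,1}:\dots:\lambda_{p_j,n}]\bigr)_{j\leqslant\rho},
\]
is smooth at some point. By Proposition~\ref{prop:mono}, it is smooth over
a nonempty Zariski-open subset of $W^\circ$. Shrink this subset so that
Lemma~\ref{lem:resonant} holds. Each of its points in $\mathcal E$ then has
a lift which $\Phi$ sends into a product of $\rho$ rational hyperplanes.
There are countably many such products, and their preimages have
codimension $\rho$.

For~(2), note that the torsor $\widetilde W\to W^\circ$ is defined over
$\QQ$ and is geometrically irreducible. By Hilbert's irreducibility
theorem~\cite[Chapter~3]{Ser}, outside a thin set of $v\in W^\circ(K)$ the
Galois group of the fibre is $G$. We also discard the proper closed subset
where some $Dv_p$ has trace zero, and the one excluded in
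Lemma~\ref{lem:resonant}. Their $K$-points form a thin set.

For a remaining $v$, the $\QQ$-linear relations among the eigenvalues at a
zero form an $\mathfrak S_n$-stable subspace of $\QQ^n$. If this subspace
is nonzero, it contains $(1,\dots,1)$ or $(1,-1,0,\dots,0)$. The first
gives trace zero and the second gives two equal eigenvalues. Both are
excluded, so no zero is resonant. By Lemma~\ref{lem:resonant},
$v\notin\mathcal E$.
\end{proof}

\end{document}
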